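# The optimal slopes of homological stability for general linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be any ring of finite stable rank. We prove that the groups $\mathrm{GL}_n(R)$ satisfy homological stability with slope $1$ after inverting $2$, and with slope $2/3$ integrally. Both slopes are best possible for this class of rings. The best previous general slope was $1/2$, proved by van der Kallen in 1980. We also obtain slope $1$ integrally whenever the elements $u-1$, for $u$ a central unit, generate the unit ideal.

## 1. Introduction

Rings are associative, unital and nonzero, and $\operatorname{sr}(R)$ denotes the Bass stable rank. It is $1$ for semilocal rings and at most $2$ for Dedekind domains. It is at most $e+1$ for a finite algebra over a commutative noetherian ring of dimension $e$.

The groups $\mathrm{GL}_n(R)$ satisfy *homological stability with slope $\lambda$* and coefficients $\Bbbk$ if, for some constant $c$,
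$$H_d(\mathrm{GL}_n(R),\mathrm{GL}_{n-1}(R);\Bbbk)=0\quad\text{for } d<\lambda n-c .$$

### Previous results

Following Maazen [Ma] and Charney [Ch], van der Kallen [vdK] proved integral stability with slope $1/2$ for all rings of finite stable rank. Suslin [Su2] gave another proof, and Friedrich [Fr] treated non-free modules. This has remained the best known slope even for general Dedekind domains; see [RW1] and [Wa, §1]. Larger slopes were known for special rings.

* **Slope $1$, integrally:** rings with many units, by Nesterenko–Suslin [NS] and Guin [Gu], and fields other than $\mathbb F_2$, by Quillen (see [SW], [GKRW2]).
* **Slope $1$, rationally:** rings of integers of number fields, by Li–Sun [LS].
* **Slope $1$ over $\mathbb Z[1/2]$:** the rational, Gaussian and Eisenstein integers, by Kupers–Miller–Patzt [KMP]. Bernard–Miller–Sroka [BMS] extended this to Hermite rings with invariant basis number whose complexes of partial bases are all Cohen–Macaulay. Their examples are rings of stable rank $1$, Euclidean domains and certain rings of $S$-integers.
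* **Slope $2/3$ at the prime $2$:** the rings $\mathbb F_2$ [GKRW2] and $\mathbb Z$ [KMP]. See also [GKRW1, §18.2] for principal ideal domains under further hypotheses.

In the other direction, Wang [Wa] proved that the slope with $\mathbb F_2$-coefficients cannot exceed $2/3$ for $\mathbb F_2$, or for any Dedekind domain having $\mathbb F_2$ as a quotient. Which slopes up to $2/3$ hold for Dedekind domains was left open in [RW2, §11].

### New results

Let $I(R)$ be the ideal of $R$ generated by the elements $u-1$, where $u$ is a central unit. It contains $2$. For a commutative ring $\Bbbk$, consider the condition
$$\Bbbk\otimes_{\mathbb Z}R/I(R)=0.\tag{$*$}$$
It holds for **every** ring $R$ when $\Bbbk=\mathbb Z[1/2]$. It holds for $\Bbbk=\mathbb Z$ when $I(R)=R$.

**Theorem A.** *Suppose that $\operatorname{sr}(R)\le s$ and that $(*)$ holds. Let $P$ be a finitely generated projective $R$-module, possibly zero. Put $V_n=P\oplus R^n$ and $G_n=\mathrm{GL}(V_n)$.*

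1. *$H_d(G_n,G_{n-1};\Bbbk)=0$ for $d\le n-s$.*
2. *Let $F$ be a covariant polynomial functor of degree $\le q$ from finitely generated projective $R$-modules to $\Bbbk$-modules, with $F(0)=0$. Then $H_d(G_n;F(V_n))=0$ for $2d+q\le 2(n-s)+1$.*
3. *For all $k$, the inclusion $G_n\to \mathrm{Aff}_{n,k}:=\operatorname{Hom}(R^k,V_n)\rtimes G_n$ is an isomorphism on $H_d(-;\Bbbk)$ for $d\le n-s+1$.*

**Theorem B.** *Let $R$ be any ring and let $s\ge\max(2,\operatorname{sr}(R))$ be an integer. Then*
$$H_d(\mathrm{GL}_n(R),\mathrm{GL}_{n-1}(R);\mathbb Z)=0\quad\text{for } d<\tfrac23(n-s).$$

Both slopes are optimal. For Theorem A, we have $H_n(\mathrm{GL}_n(\mathbb C),\mathrm{GL}_{n-1}(\mathbb C);\mathbb Z)\cong K_n^M(\mathbb C)$ by [NS], and this group is rationally nonzero. So for $s=1$ even the constant is optimal. For Theorem B, Wang's theorem now shows that the best integral slope is exactly $2/3$ for every Dedekind domain with a residue field $\mathbb F_2$. We do not claim that the constant in Theorem B is optimal: for $\mathbb F_2$ and $\mathbb Z$, the known range is $d<\frac23(n-1)$.

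Over $\mathbb Z[1/2]$, Theorem A covers all Dedekind domains, all finitely generated commutative rings, and integral group rings of finite groups. It gives slope $1$ integrally for commutative semilocal rings with no residue field $\mathbb F_2$, such as $\mathbb Z/p^r$ and $\mathbb Z_p$ for odd $p$. It does the same for all algebras of finite stable rank over $\mathbb Z[1/2]$ or over a field other than $\mathbb F_2$. The proof also recovers the main theorem of [BMS] with its exact range (Remark 3.1).

### Method

Nesterenko and Suslin use many units to show that affine groups and general linear groups have the same homology in all degrees. This is false for general rings, but only the range in Theorem A(3) is needed. We prove the three parts of Theorem A by a simultaneous induction. The key is Lemma 2.2, which shows that passing to a stabilizer lowers the degree of the coefficient functor by two rather than by one.

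For Theorem B we prove a vanishing theorem of slope $2/3$ for Volodin spaces that holds over every ring (§4). We transfer it to $\mathrm{GL}_n(R)$ by a theorem of Suslin, and convert it into stability by a nilpotence argument (§5).

**Conventions.** $R$-modules are right modules, $C_*$ denotes normalized chains, and $C[k]$ is the complex $C$ shifted up by $k$. A chain map is *$m$-connected* if it is an isomorphism on homology in degrees $<m$ and onto in degree $m$. For exhaustive filtrations that are bounded below, a filtered map is $m$-connected if it is so on each graded piece.

## 2. Polynomial functors and central units

In §§2–3 we assume $(*)$. A *functor* is a covariant functor from finitely generated projective $R$-modules to $\Bbbk$-modules. It splits as $F=F(0)\oplus\overline F$, and is *reduced* if $F(0)=0$. It has *degree $\le q$* if its cross effect $\mathrm{cr}_{q+1}F$ vanishes. We use the following standard facts [EM].

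* **(P1)** Functors of degree $\le q$ are closed under subquotients and extensions. Degree bounds add under $\otimes_{\mathbb Z}$ and $\operatorname{Tor}^{\mathbb Z}$.
* **(P2)** If $\deg F\le q$, then $F(-\oplus A)$ has degree $\le q$ and $F(-\oplus A)/F(-)$ has degree $\le q-1$. For parallel morphisms $f,v_0,\dots,v_q$,
$$\sum_{J\subset\{0,\dots,q\}}(-1)^{|J|}F\Big(f+\sum_{i\in J}v_i\Big)=0 .$$
* **(P3)** If $\deg F\le q$ with $q\geq1$, then $\mathrm{cr}_qF$ is additive in each variable. The natural map $\mathrm{cr}_qF(V,\dots,V)\to F(V)$ has cokernel of degree $\le q-1$.

Let $T$ be the group of central units of $R$. It acts naturally on every module, and hence on every functor. So $H_i(T;F)$ is again a functor, and $T$ acts trivially on it. It is reduced if $F$ is. Its degree is at most $\deg F$, because cross effects are natural direct summands.

**Lemma 2.1.**

(a) *If $F$ is additive, its coinvariants $F_T$ vanish. In particular, a reduced functor of degree $\le1$ with trivial $T$-action is zero.*

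(b) *If $H_{d-i}(\mathrm{GL}(V);H_i(T;F)(V))=0$ for all $i\ge0$, then $H_d(\mathrm{GL}(V);F(V))=0$.*

*Proof.* (a) $F(R)_T$ is a module over $\Bbbk\otimes R/I(R)=0$, and every $V$ is a summand of some $R^m$.

(b) Since $T$ maps to the centre of $\mathrm{GL}(V)$, multiplication $\mathrm{GL}(V)\times T\to \mathrm{GL}(V)$ is a split surjection of groups. So $H_d(\mathrm{GL}(V);F(V))$ is a retract of $H_d(\mathrm{GL}(V)\times T;F(V))$. The latter vanishes by the Hochschild–Serre spectral sequence. ∎

Fix $A=R^k$ with $k\ge1$. An element $v\in\operatorname{Hom}(A,V)$ acts on $V\oplus A$ by $g_v(x,a)=(x+v(a),a)$. Define functors
$$F_j(V)=H_j\big(\operatorname{Hom}(A,V);F(V\oplus A)\big).$$
Note that $T$ acts on $F_j(V)$ through its action on $V$ only.

**Lemma 2.2.** *Let $F$ be reduced of degree $\le q$, where $q\ge2$, and suppose that $T$ acts trivially on $F$. Then*
$$\deg H_i(T;F_j)\le q-2+2(i+j)\qquad\text{for all } i,j\ge0 .$$

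*Proof.* **A first bound.** By the Künneth theorem, a smash product of more than $j$ connected spaces has no reduced homology in degree $j$. Hence $V\mapsto H_j(\operatorname{Hom}(A,V);\mathbb Z)$ has degree $\le j$.

Filter $F(V\oplus A)$ by powers of the augmentation ideal of $\operatorname{Hom}(A,V)$. This filtration is natural in $V$, and its $(q+1)$st term is zero by (P2). Its quotients have trivial action and degree $\le q$. By (P1) and the universal coefficient theorem,
$$\deg F_j\le q+j .$$
This proves the lemma unless $(i,j)$ is $(0,1)$ or $(0,0)$.

**The case $(0,1)$.** The group $\operatorname{Hom}(A,V)$ acts trivially on $F(V)\subset F(V\oplus A)$. With $\Delta(V)=F(V\oplus A)/F(V)$, we get an exact sequence
$$\operatorname{Hom}(A,V)\otimes_{\mathbb Z}F(V)\to F_1(V)\to H_1(\operatorname{Hom}(A,V);\Delta(V)).$$
Since $\deg\Delta\le q-1$, the argument above shows that the last term has degree $\le q$. On the first term, $T$ acts only through the additive factor $\operatorname{Hom}(A,V)$, so its coinvariants vanish by Lemma 2.1(a). Thus $(F_1)_T$ is a subquotient of the last term, and has degree $\le q$.

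**The case $(0,0)$.** The construction $F\mapsto(F_0)_T$ is right exact. Put $\Phi=\mathrm{cr}_qF$. The cokernel of $\Phi(V,\dots,V)\to F(V)$ is reduced of degree $\le q-1$, with trivial $T$-action. It is zero if $q=2$, and otherwise it is handled by induction on $q$. So we may assume that $F(V)=\Phi(V,\dots,V)$. The $T$-action on this functor is still trivial.

Now $F(V\oplus A)=\bigoplus_{J\subset\{1,\dots,q\}}\Phi_J(V)$, where $\Phi_J$ has $A$ in the positions of $J$ and $V$ in the others. We show that the summands with $|J|\le1$ map to zero in $(F_0)_T$.

For $y\in\Phi(V,\dots,V,A)$, additivity gives
$$g_vy-y=\Phi(1,\dots,1,v)\,y .$$
These elements span $\Phi_\emptyset(V)$, because $1_V$ is a sum of maps that factor through $A$. So $\Phi_\emptyset$ maps to zero.

For $u\in T$, the automorphism $u\oplus u$ acts trivially on $F(V\oplus A)$. Hence $u\oplus1_A$ acts in the same way as $1_V\oplus u^{-1}$. If $|J|=1$, then $\Phi_J$ is additive in $A$, so it maps to zero by Lemma 2.1(a).

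Therefore $(F_0)_T$ is a quotient of $\bigoplus_{|J|\ge2}\Phi_J$, which has degree $\le q-2$. ∎

## 3. Proof of Theorem A

For $k\ge0$, let $C^n_k$ be the free abelian group on the surjections $\phi=(\phi_1,\dots,\phi_k)\colon V_n\to R^k$. The alternating sum of the maps that delete a coordinate makes $C^n$ a complex of $G_n$-modules, with $C^n_0=\mathbb Z$. Two surjections onto $R^k$ lie in the same orbit exactly when their kernels are isomorphic. We need two facts.

* **(U1)** $H_k(C^n)=0$ for $k\le n-s$.
* **(U2)** $G_n$ acts transitively on the surjections $V_n\to R^k$ for $k\le n-s$.

Surjections are the same as unimodular sequences in the dual of $V_n$, and stable rank is left–right symmetric [Va]. So (U1) is van der Kallen's connectivity theorem [vdK, Theorem 2.6], as extended in [Fr, Theorem 2.4]. Fact (U2) is the cancellation theorem [Fr, Proposition 2.7].

Let $p_k\colon V_n=V_{n-k}\oplus R^k\to R^k$ be the projection. Its stabilizer is $\mathrm{Aff}_{n-k,k}$.

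Write $(1)_n$, $(2)_n$, $(3)_n$ for the three assertions of Theorem A, and put $N=n-s$. The following three steps prove them by induction on $n$. Unspecified coefficients are $\Bbbk$.

### Step 1: $(2)_n$ implies $(3)_n$

For $j\ge1$, the functor $H_j(\operatorname{Hom}(R^k,-);\Bbbk)$ is reduced of degree $\le j$. If $d\le N+1$, then $2(d-j)+j\le 2N+1$. So the Hochschild–Serre spectral sequence of $\mathrm{Aff}_{n,k}\to G_n$ vanishes outside its bottom row in total degrees $\le N+1$. As the extension is split, $(3)_n$ follows.

### Step 2: $(3)_m$ for all $m<n$ implies $(1)_n$

This is the degeneration argument of [NS], carried out in a range. We may assume $N\ge1$.

Filter $K^n=C_*(G_n;C^n\otimes\Bbbk)$ by the degree $k$ in $C^n$. By (U1), $H_d(K^n)=0$ for $d\le N$. By (U2) and Shapiro's lemma, the subcomplex $K^n_{\le1}$ computes $H_*(G_n,\mathrm{Aff}_{n-1,1})$. By $(3)_{n-1}$, this agrees with $H_*(G_n,G_{n-1})$ in degrees $\le N$. It therefore suffices to prove that
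$$H_e(K^n)\to H_e(K^n/K^n_{\le1})\quad\text{is onto for } e\le N+1. \tag{3.1}$$

For a surjection $(a,b)\colon V_n\to R^2$, the chain
$$z(a,b)=(a,b)-(a,a+b)+(b,a+b)$$
is a cycle in $C^n$ whose three terms lie in one orbit. So it lifts the class of $(a,b)$ in $H_2(K^n/K^n_{\le1})=(C_2^n\otimes\Bbbk)_{G_n}$. This proves (3.1) if $N=1$.

Suppose $N\ge2$, and take $(a,b)=p_2$. Extend functionals on $V_{n-2}$ by zero on $R^2$. Concatenation with $z(a,b)$ is then a $G_{n-2}$-equivariant chain map $\theta\colon C^{n-2}[2]\to C^n$. We claim that the composite
$$K^{n-2}[2]\to K^n\to K^n/K^n_{\le1}$$
is $(N+1)$-connected, which implies (3.1). It is enough to show that
$$\theta_k\colon C_*(G_{n-2};C^{n-2}_{k-2}\otimes\Bbbk)\to C_*(G_n;C^n_k\otimes\Bbbk)$$
is $(N+1-k)$-connected for $2\le k\le N+1$.

Let $k\le N$. By (U2) and $(3)_{n-k}$, both sides have the homology of $G_{n-k}$ in degrees $\le N+1-k$. Each of the three terms of $\theta(p_{k-2})$ has the form $p_k\circ(1\oplus h)$ with $h\in \mathrm{GL}_k(R)$. Since $1\oplus h$ centralizes $G_{n-k}$, each term induces the identity on $H_*(G_{n-k})$. So $\theta_k$ induces $1-1+1=1$ in these degrees.

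Let $k=N+1$. We need surjectivity on $H_0$. By (U2), every orbit contains a surjection $\phi$ that begins with $a,b$. Restrict its remaining coordinates to $V_{n-2}$, obtaining a surjection $\psi$. All three terms of $\theta(\psi)$ have the same kernel as $\phi$. So $\theta(\psi)$ represents the class of $\phi$. This proves the claim.

### Step 3: $(1)_m$ for $m\le n$ and $(2)_m$ for $m<n$ imply $(2)_n$

Let $d\geq0$ and $2d+q\le2N+1$. By Lemma 2.1 we may assume that $T$ acts trivially on $F$ and that $q\ge2$. Then $d\le N-1$.

Let $D$ be the complex with $D_k=F(R^k)$ for $k\ge0$, whose differential is the alternating sum of the coordinate deletions. Inserting $0$ as a new first coordinate gives a contracting homotopy, so $D$ is acyclic. Also $D_0=0$. Give $D$ the trivial $G_n$-action. Evaluation, $\phi\otimes y\mapsto F(\phi)y$, is an equivariant chain map $C^n\otimes F(V_n)\to D$.

We claim that for $1\le k\le d+2$ the induced map
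$$\varepsilon_k\colon C_*(G_n;C^n_k\otimes F(V_n))\to C_*(G_n;F(R^k))$$
is $(d+2-k)$-connected.

Consider the map
$$\iota_k\colon C_*(G_{n-k};F(R^k))\to C_*(G_n;C_k^n\otimes F(V_n))$$
given by $y\mapsto p_k\otimes y$, using $R^k\subset V_n$. The composite $\varepsilon_k\iota_k$ is the stabilization map with constant coefficients. By (1) it is $(N+1-k)$-connected, and hence $(d+2-k)$-connected. So it suffices to show that $\iota_k$ is an isomorphism on $H_t$ for $0\le t\le d+1-k$.

For such $t$ we have $k\le N$. By (U2), the target of $\iota_k$ computes $H_*(\mathrm{Aff}_{n-k,k};F(V_{n-k}\oplus R^k))$. Its Hochschild–Serre spectral sequence has
$$E^2_{e,j}=H_e(G_{n-k};F_j(V_{n-k})),$$
with $F_j$ as in §2. The map $\iota_k$ is split injective, and it accounts exactly for the constant summands $F_j(0)$.

By Lemma 2.1(b), it remains to show that
$$H_{t-i-j}\big(G_{n-k};H_i(T;\overline{F_j})(V_{n-k})\big)=0\qquad\text{for all } i,j\ge0 .$$
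This follows from Lemma 2.2 and $(2)_{n-k}$, because
$$2(t-i-j)+\big(q-2+2(i+j)\big)=2t+q-2\le 2d+q-2k\le2(N-k)+1 .$$
The claim is proved.

Put $L=C_*(G_n;C^n\otimes F(V_n))$, with subcomplex $L_0=C_*(G_n;F(V_n))$. By the claim, $L/L_0\to C_*(G_n;D)$ is $(d+2)$-connected. Its target is acyclic, so $H_{d+1}(L/L_0)=0$. By (U1), $H_d(L)=0$. Hence $H_d(L_0)=0$. This completes Step 3 and the proof of Theorem A. ∎

**Remark 3.1.** Stable rank was used only through (U1) and (U2). For the rings of [BMS], both hold with $P=0$ and $s=1$. Indeed, (U2) follows from the Hermite property and invariant basis number. Fact (U1) follows from the Cohen–Macaulay property by [RWW, Proposition 2.14].

## 4. A vanishing theorem for Volodin spaces

From now on homology is integral unless stated otherwise. In this section $R$ is an arbitrary ring.

For a finite set $S$, put $G_S=\mathrm{GL}(R^S)$. Regard $G_{S'}$ as a subgroup of $G_S$ for $S'\subset S$. A simplex of the nerve $BG_S$ is a tuple of matrices.

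* Its *components* are the blocks of the finest partition of $S$ for which all these matrices are block diagonal.
* An element $i\in S$ is *idle* if the simplex lies in $BG_{S\setminus\{i\}}$.

For $Y\subset BG_S$, let $\partial Y$ consist of the simplices of $Y$ that have an idle element.

For a strict partial order $\prec$ on $S$, let $U_\prec$ be the group of matrices $1+(a_{ij})$ with $a_{ij}=0$ unless $i\prec j$. The *Volodin space* is
$$X_S=\bigcup_\prec BU_\prec\subset BG_S .$$
In $X_S$, the idle elements of a simplex are exactly its one-element components.

Our complexes carry a second grading, the *rank* $n=|S|$. We say that a complex has *excess $\le c$* if its homology in rank $n$ and degree $d$ vanishes whenever $2n-3d>c$. Such bounds add under derived tensor products. They are preserved by extensions and by homotopy orbits.

**Proposition 4.1.** *The complexes $\mathcal X(S)=C_*(X_S,\partial X_S)$ have excess $\le1$.*

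The proof needs two lemmas.

**Lemma 4.2.** *Let $|S|\ge2$, and let $X_S^{\mathrm{dec}}\subset X_S$ consist of the simplices with more than one component. Then $H_d(X_S,X_S^{\mathrm{dec}})=0$ for $d<|S|-1$.*

*Proof.* The finite family of subspaces $BU_\prec$ is closed under intersection. By Mayer–Vietoris, it suffices to prove the assertion for each pair $(BU,BU\cap X^{\mathrm{dec}}_S)$, where $U=U_\prec$.

Let $\Pi$ be the lattice of partitions of $S$, with the one-block partition $\hat1$ as its greatest element. Let $U_\pi\subset U$ be the subgroup of matrices that are block diagonal for $\pi$. For a functor $\Psi$ from $\Pi$ to chain complexes, put
$$t\Psi=\operatorname{cone}\big(\operatorname{hocolim}_{\pi<\hat1}\Psi(\pi)\to\Psi(\hat1)\big).$$
For each simplex there is a least $\pi$ such that $BU_\pi$ contains it. Hence $t(\pi\mapsto C_*(U_\pi))$ computes the homology of our pair.

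Number $S$ compatibly with $\prec$. List the pairs $i\prec j$ as $(i_1,j_1),\dots,(i_m,j_m)$, with $j-i$ non-increasing. Let $Z^r\subset U$ consist of the matrices whose off-diagonal entries vanish outside the first $r$ positions. This is a central series. Putting $U^r_\pi=U_\pi/(U_\pi\cap Z^r)$, we get central extensions
$$1\to Z_\pi\to U_\pi^r\to U^{r+1}_\pi\to1,$$
natural in $\pi$. Here $Z_\pi=(R,+)$ if $i_{r+1}$ and $j_{r+1}$ lie in one block of $\pi$, and $Z_\pi=0$ otherwise.

For $\rho\in\Pi$ and an abelian group $M$, define $\Psi^r_{\rho,M}(\pi)$ to be $C_*(U_\pi^r;M)$ if $\pi\ge\rho$, and $0$ otherwise. Write $|\rho|$ for the number of blocks. We show by descending induction on $r$ that
$$H_d(t\Psi^r_{\rho,M})=0\quad\text{for } d<|\rho|-1 .$$
The lemma is the case where $r=0$, $M=\mathbb Z$ and $\rho$ is the partition into singletons.

For $r=m$ the groups are trivial. If $\rho=\hat1$ there is nothing to prove. Otherwise the poset $\{\pi:\rho\le\pi<\hat1\}$ is contractible, so $t\Psi^m_{\rho,M}$ is acyclic.

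For $r<m$, use the natural equivalence
$$C_*(U^r_\pi;M)\simeq C_*\big(U^{r+1}_\pi;\,C_*(EU^r_\pi;M)_{Z_\pi}\big),$$
and filter the inner complex by its canonical truncations. Since the extension is central, the graded pieces of $\Psi^r_{\rho,M}$ are equivalent to
$$\Psi^{r+1}_{\rho,M}\qquad\text{and}\qquad\Psi^{r+1}_{\rho',\,H_e((R,+);M)}[e]\quad(e\ge1).$$
Here $\rho'$ is obtained from $\rho$ by merging the blocks of $i_{r+1}$ and $j_{r+1}$. As $|\rho'|\ge|\rho|-1$, the induction hypothesis applies to every piece. ∎

Block sum and the shuffle map give products $\mathcal X(S)\otimes\mathcal X(S')\to\mathcal X(S\sqcup S')$. They are strictly associative and graded commutative, and $\mathcal X(\emptyset)=\mathbb Z$. An elementary matrix gives a $1$-cycle $[e_{ij}(a)]\in\mathcal X(\{i,j\})$.

**Lemma 4.3.** *For distinct $i,j,k,l$, every product $[e_{ij}(a)]\cdot[e_{kl}(b)]$ vanishes in $H_2(\mathcal X(\{i,j,k,l\}))$.*

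*Proof.* After relabelling, it suffices to treat $[e_{13}(a)]\cdot[e_{24}(-b)]$. We show that it vanishes already in $H_2(BU,\partial BU)$, where $U$ is the group of upper unitriangular $4\times4$ matrices.

The group $\Gamma=\pi_1(\partial BU)$ surjects onto $U$; let $\Lambda$ be the kernel. By the relative Hurewicz theorem, $H_2(BU,\partial BU)=\Lambda/[\Gamma,\Lambda]$. Work in the central extension $\Gamma/[\Gamma,\Lambda]$ of $U$. Elementary matrices have canonical lifts $x_{ij}(c)$ to this group. These lifts satisfy every relation of $U$ that involves at most three indices. Put
$$f=x_{12}(a),\quad f'=x_{13}(a),\quad g=x_{34}(b),\quad g'=x_{24}(-b).$$
Our class is represented by a torus. Up to sign it corresponds to the commutator $[f',g']$.

The commutators $[f,g]$ and $[f',g']$ are central, as they are trivial in $U$. The three-index relations give
$$[f,f']=[g,g']=1,\qquad [f,g']=x_{14}(-ab),\qquad[f',g]=x_{14}(ab).$$
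They also show that $x_{14}(ab)$ commutes with $f,f',g,g'$. So these four elements generate a group of nilpotency class $\le2$, in which commutators are bimultiplicative.

Conjugation by $x_{23}(-1)$ sends $f$ to $ff'$ and $g$ to $gg'$, and it fixes the central element $[f,g]$. Therefore
$$[f,g]=[ff',gg']=[f,g]\,x_{14}(-ab)\,x_{14}(ab)\,[f',g'] .$$
Hence $[f',g']=1$. ∎

*Proof of Proposition 4.1.* We work with chain complexes indexed by finite sets, with the tensor product
$$(C\otimes C')(S)=\bigoplus_{S=S_1\sqcup S_2}C(S_1)\otimes C'(S_2).$$
If $C(\emptyset)=0$, the free commutative algebra on $C$ is
$$\operatorname{Sym}(C)(S)=\bigoplus_{\pi}\ \bigotimes_{B\in\pi}C(B),$$
where $\pi$ runs over the partitions of $S$.

Let $E$ be supported on two-element sets, with $E(\{i,j\})$ free abelian on symbols $y_{ij}(a)$ and $y_{ji}(a)$ of degree $2$, for $a\in R$. Form the Koszul complex
$$\mathcal K=\mathcal X\otimes\operatorname{Sym}(E),\qquad dy_{ij}(a)=[e_{ij}(a)] .$$

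**$\mathcal K$ has excess $\le0$.** Filter $\mathcal K(S)$ by the number of components of the simplex plus the number of symbols $y$. This filtration is finite, and the differential cannot decrease this number.

Let $Q(B)=C_*(X_B,X_B^{\mathrm{dec}})$ for $|B|\ge2$, and $Q(B)=0$ otherwise. By the Eilenberg–Zilber theorem, the associated graded of $\mathcal K$ is quasi-isomorphic to $\operatorname{Sym}(Q')$. Here $Q'=Q\oplus E$, with $dy_{ij}(a)=[e_{ij}(a)]$.

If $|B|=2$, the elementary matrices generate $H_1(Q(B))$, so $Q'(B)$ has homology only in degrees $\ge2$. If $|B|\ge3$, it has homology only in degrees $\ge|B|-1\ge\frac23|B|$, by Lemma 4.2. Thus $Q'$ has excess $\le0$. So do $\operatorname{Sym}(Q')$ and $\mathcal K$.

**Induction on $n=|S|$.** We prove two statements together.

(a) If $2n-3d\ge1$, then $H_d(\mathcal X(S))$ is spanned by products $[e_{ij}(a)]\cdot w$ of homology classes.

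(b) If $2n-3d\ge2$, then $H_d(\mathcal X(S))=0$.

Filter $\mathcal K$ now by the number $r$ of symbols $y$. The resulting spectral sequence has $r$th column $H_*(\mathcal X)\otimes\operatorname{Sym}^r(E)$ on its first page. On the second page, the entry of column $0$ in degree $d$ is $H_d(\mathcal X(S))$ modulo the products in (a).

Suppose $2n-3d\ge1$. A later differential into this entry comes from a column $r\ge2$. Its source involves $H_*(\mathcal X)$ in rank $n-2r$ and degree $d+1-2r$. Since
$$2(n-2r)-3(d+1-2r)=(2n-3d)+2r-3\ge2,$$
the source vanishes by (b) in lower rank. The abutment also vanishes in degree $d$, as $\mathcal K$ has excess $\le0$. This proves (a).

If $2n-3d\ge2$, then (a) applies also to the classes $w$, which have rank $n-2$ and degree $d-1$. So $H_d(\mathcal X(S))$ is spanned by multiples of the products in Lemma 4.3, and it vanishes. This proves (b), which is the proposition. ∎

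## 5. Proof of Theorem B

Fix $s\ge\max(2,\operatorname{sr}(R))$. Write $G_n=\mathrm{GL}_n(R)$ and $G_\infty=\bigcup_nG_n$.

### 5.1. From Volodin spaces to general linear groups

Let $W_S\subset EG_S$ be the preimage of $X_S$. The group $G_S$ acts freely on $W_S$ with quotient $X_S$. Write $X_n,W_n$ when $S=\{1,\dots,n\}$, and $X_\infty,W_\infty$ for their unions. We use two theorems of Suslin.

* **(S1)** [Su1] The sequence $X_\infty\to BG_\infty\to BG_\infty^+$ is a homotopy fibre sequence.
* **(S2)** [Su2, Theorem 4.1] The map of unstable Volodin $K$-groups $\pi_{i-1}W_n\to\pi_{i-1}W_{n+1}$ is onto for $n\ge\operatorname{sr}(R)+i-1$, and bijective for $n\ge\operatorname{sr}(R)+i$.

For $i=1,2$, statement (S2) is the classical stability theorem for $K_1$ and $K_2$. We use (S2) only through its consequence
$$H_j(W_\infty,W_S)=0\quad\text{for } j\le|S|-s. \tag{5.1}$$

**Proposition 5.1.** *The complexes $C_*(BG_n,\partial BG_n)$ have excess $\le2s-3$.*

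*Proof.* Suppose $2n-3d\ge2s-2$. If $d=0$, then $n\geq 1$ and the vanishing is clear. If $d\ge1$, then $2(n-d)\ge2s-1$, so $d\le n-s$. Also $2n-3d\ge2$.

For $S\subset\{1,\dots,n\}$ put
$$Y_S=EG_S\times_{G_S}W_\infty,\qquad Y'_S=EG_S\times_{G_S}W_S\simeq X_S .$$
These are $n$-cubes of spaces. On chains, the total cofibre of $Y'$ is equivalent to $C_*(X_n,\partial X_n)$. That of $Y$ is $C_*(Y_n,\partial Y_n)$, where $\partial Y_n$ is the preimage of $\partial BG_n$.

The cone of the map between these total cofibres has a finite filtration with pieces $C_*(Y_S,Y'_S)[n-|S|]$. By (5.1), these pieces have no homology in degrees $\le n-s$. Proposition 4.1 now gives
$$H_j(Y_n,\partial Y_n)=0\quad\text{for } j\le d .$$

The spaces $Y_n$ and $\partial Y_n$ are the homotopy pullbacks of $X_\infty\to BG_\infty$ to $BG_n$ and $\partial BG_n$. By (S1), they are the homotopy fibres of $BG_n$ and $\partial BG_n$ over $BG_\infty^+$. The relative Serre spectral sequence, with local coefficients,
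$$H_i\big(BG_\infty^+;H_j(Y_n,\partial Y_n)\big)\Longrightarrow H_{i+j}(BG_n,\partial BG_n),$$
shows that $H_d(BG_n,\partial BG_n)=0$. ∎

### 5.2. Symmetrization

The space $\partial BG_n$ is a union of $n$ conjugates of $BG_{n-1}$. To pass to a single one, we use modules over an $E_\infty$-algebra, in the manner of [GKRW1].

Let $\mathbf S=\bigoplus_mC_*(B\Sigma_m)$, an $E_\infty$-algebra graded by the rank $m$. Let $\sigma\in H_0(\Sigma_1)$ and $\xi\in H_1(\Sigma_2)$ be the generators. For an $\mathbf S$-module $\mathbf N$ and a homogeneous class $y\in H_*(\mathbf S)$, write $\mathbf N/y$ for the cone of multiplication by $y$. It is again an $\mathbf S$-module, and the construction is exact in $\mathbf N$. Put $\mathbf N/(\sigma,\xi)=(\mathbf N/\sigma)/\xi$.

**Lemma 5.2.** *$\mathbf S/(\sigma,\xi)$ has excess $\le0$.*

*Proof.* Its homology groups are finitely generated, so we may check this modulo each prime $p$. The ring $H_*(\mathbf S;\mathbb F_p)$ is free graded commutative on $\sigma$ and certain iterated Dyer–Lashof operations on $\sigma$ [CLM, I.4].

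For $p=2$, the generators other than $\sigma$ and $\xi$ have rank $2$ and degree $\ge2$, or rank $2^k\ge4$ and degree $\ge2^k-1$. In each case the degree is at least $2/3$ of the rank.

For odd $p$, every generator other than $\sigma$ has degree at least its rank. So $\mathbf S/\sigma$ already has excess $\le0$ modulo $p$. Taking the cone of $\xi$ attaches a copy shifted by $2$ in both rank and degree, which preserves the bound. ∎

Let $\Sigma_{n-1}$ act on $G_n$ by permuting the first $n-1$ coordinates. Define $\mathbf M$ in rank $n\ge1$ as the homotopy orbits
$$\mathbf M(n)=C_*(BG_n,BG_{n-1})_{h\Sigma_{n-1}} .$$
Adjoining idle coordinates in front makes $\mathbf M$ an $\mathbf S$-module.

**Lemma 5.3.** *$\mathbf M/(\sigma,\xi)$ has excess $\le2s-3$.*

*Proof.* The complex $C_*(BG_n,BG_{n-1})$ is spanned by the simplices in which the last coordinate is not idle. Filter it by the number $m$ of non-idle coordinates. This gives an increasing filtration of $\mathbf M$ by submodules, finite in each rank.

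Before taking orbits, the $m$th graded piece in rank $n$ is induced from the $(\Sigma_{n-m}\times\Sigma_{m-1})$-complex $C_*(BG_m,\partial BG_m)$, on which $\Sigma_{n-m}$ acts trivially. So the $m$th graded piece of $\mathbf M$ is the free module
$$\mathbf S\otimes C_*(BG_m,\partial BG_m)_{h\Sigma_{m-1}},$$
with the second factor in rank $m$. Now apply Proposition 5.1 and Lemma 5.2. ∎

### 5.3. Nilpotence

The action of $\Sigma_{n-1}$ is conjugation by permutation matrices in $G_{n-1}$. Hence $(g,\tau)\mapsto(g\tau,\tau)$ identifies the semidirect products with direct products, and
$$\mathbf M(n)\simeq C_*(G_n\times\Sigma_{n-1},\,G_{n-1}\times\Sigma_{n-1}). \tag{5.2}$$
In particular, $H_d(G_n,G_{n-1})$ is a direct summand of $H_d(\mathbf M(n))$.

An operator is *locally nilpotent* if every element is killed by some power of it.

**Lemma 5.4.** *The classes $\sigma$ and $\xi$ act locally nilpotently on $H_*(\mathbf M)$.*

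*Proof.* By van der Kallen's stability theorem [vdK], for fixed $d$ we have
$$H_j(G_n,G_{n-1})=0\quad\text{for all } j\le d \text{ and all large } n. \tag{5.3}$$
Together with (5.2), this proves the assertion for $\sigma$.

Under (5.2), block sum makes $H_*(\mathbf M)$ a module over the graded commutative ring
$$\bigoplus_mH_*(\mathrm{GL}_m(\mathbb Z)\times\Sigma_m).$$
The ring $H_*(\mathbf S)$ acts through the diagonal maps $\Sigma_m\to \mathrm{GL}_m(\mathbb Z)\times\Sigma_m$.

Let $\tau$ be the transposition. Put $x=[e_{12}(1)]\in H_1(\mathrm{GL}_2(\mathbb Z))$ and $\eta=[-1]\in H_1(\mathrm{GL}_1(\mathbb Z))$. Then $2x=0$, since $e_{12}(1)$ is conjugate to its inverse. Also $\sigma x=0$, since elementary matrices are commutators in $\mathrm{GL}_3(\mathbb Z)$. The identity
$$\tau=\operatorname{diag}(1,-1)\,e_{12}(1)\,e_{21}(-1)\,e_{12}(1)$$
gives $[\tau]=x+\sigma\eta$ in $H_1(\mathrm{GL}_2(\mathbb Z))$. Thus $\xi$ acts as
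$$x+\sigma\eta+\xi',\qquad \xi'=[(1,\tau)] .$$
These three classes are killed by $2$, so they commute. It suffices to show that each acts locally nilpotently.

For $\sigma\eta$ this follows from the case of $\sigma$.

The action of $(\xi')^k$ on $H_d(\mathbf M(n))$ can be computed by first stabilizing the general linear factor and then multiplying in the symmetric factor. So it factors through
$$H_d(G_{n+2k}\times\Sigma_{n-1},\,G_{n+2k-1}\times\Sigma_{n-1}),$$
which vanishes for large $k$ by (5.3).

Finally, $x$ is nilpotent in $\bigoplus_mH_*(\mathrm{GL}_m(\mathbb Z))$. We adapt a calculation of [GKRW2]. In mod $2$ homology, $Q^1\sigma=[\tau]$ and $Q^1x=x^2$, so the Cartan formula gives
$$0=Q^2(\sigma x)=\sigma^2\,Q^2x+[\tau]\,x^2=\sigma^2\,Q^2x+x^3 .$$
Multiplying by $x$ gives $x^4=0$ in mod $2$ homology. Hence $x^4$ is divisible by $2$ in integral homology, and $x^5=0$. ∎

**Lemma 5.5.** *Let $y\in H_*(\mathbf S)$ have rank $a$ and degree $b$, with $e=2a-3b\ge0$. Suppose that $y$ acts locally nilpotently on $H_*(\mathbf N)$ and that $\mathbf N/y$ has excess $\le c$. Then $\mathbf N$ has excess $\le c+3-e$.*

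*Proof.* Let $w\ne0$ be a class of rank $n$ and degree $d$. Choose $k\ge0$ with $y^kw\ne0$ and $y^{k+1}w=0$. By the long exact sequence, $y^kw$ is the boundary of a nonzero class of $\mathbf N/y$. That class has rank $n+(k+1)a$ and degree $d+(k+1)b+1$. Hence
$$(2n-3d)+(k+1)e-3\le c,$$
and so $2n-3d\le c+3-e$. ∎

### 5.4. Conclusion

By Lemma 5.4 and the long exact sequence of the cone, $\xi$ acts locally nilpotently on $H_*(\mathbf M/\sigma)$. Lemma 5.3 and Lemma 5.5 with $y=\xi$ and $e=1$ show that $\mathbf M/\sigma$ has excess $\le2s-1$. Lemma 5.5 with $y=\sigma$ and $e=2$ then shows that $\mathbf M$ has excess $\le2s$.

By (5.2), $H_d(G_n,G_{n-1};\mathbb Z)=0$ whenever $2n-3d>2s$. This is Theorem B. ∎
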